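# Approximate Arborescence Packing and Minimum-Cost $k$-Arborescences in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute a $(1+\varepsilon)$-approximate maximum fractional arborescence packing of an unweighted $m$-edge digraph in expected time $m^{1+o(1)}/\varepsilon^2$. This settles the approximate case of an open problem of Fleischmann, Li, Saranurak and Wang. The best previous factor in almost-linear time was $n^{o(1)}$, due to Jiang, Long, Saranurak and Wang. We also reduce their congestion for $k$ arborescences from $n^{o(1)}$ to $O(\log m/\log\log m)$, and we do not need their expander-routing assumption. The main tool is an $m^{1+o(1)}$-time algorithm that finds an exactly minimum-cost union of $k$ edge-disjoint arborescences, for every $k$.

## 1. Introduction

Let $G=(V,E)$ be a directed multigraph with $n\ge2$ vertices, $m\ge2$ edges and a root $r$. An *arborescence* is a spanning tree directed away from $r$. We identify it with its indicator vector. A *rooted cut* is a nonempty set $S\subseteq V\setminus\{r\}$, and $\delta(S)$ is the set of edges entering $S$.

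Given integer capacities $c$, put $\lambda=\min_S c(\delta(S))$. A *fractional packing* is a family of arborescences $T_i$ with weights $\alpha_i\ge0$ such that $\sum_i\alpha_iT_i\le c$. Its *value* is $\sum_i\alpha_i$. Edmonds [Edm73] proved that the maximum value is $\lambda$, and that integer weights attain it. The *congestion* of a list of arborescences is the largest number of them that share an edge.

We delete loops and edges entering $r$, and assume that $r$ reaches every vertex. Unless stated otherwise, all input integers and $1/\varepsilon$ are at most $m^{O(1)}$ in absolute value.

### 1.1 Previous results

Jiang, Long, Saranurak and Wang [JLSW25] gave two $m^{1+o(1)}$-time algorithms. The first approximates $\lambda$ within a factor $O(\log^5n)$. The second returns either a rooted cut of size less than $k$, or $k$ arborescences with congestion $n^{o(1)}$. In the arXiv version, the second algorithm assumes a directed expander-routing theorem that is stated without proof.

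**Cuts.** Quanrud [Qua25] and Mosenzon [Mos25] obtained $(1+\varepsilon)$-approximations in almost-linear time. Fleischmann, Li, Saranurak and Wang [FLSW26] then computed $\lambda$ exactly in randomized $m^{1+o(1)}$ time.

**Packings.** The best known bounds for unweighted graphs are as follows.

- An exact packing takes $O(k^2n^2)$ time [Gab95] or $\tilde O(m\,\mathrm{poly}(k))$ time [BHKP08].
- A $(1+\varepsilon)$-approximate fractional packing takes $\tilde O(mk)$ time for fixed $\varepsilon$ [CLN+21].
- The method of [FLSW26] samples one arborescence with nearly optimal edge marginals in $m^{1+o(1)}$ time. Taking $k$ samples costs $km^{1+o(1)}$.

The authors of [FLSW26] write: "An almost-linear time algorithm for exact or $(1+\varepsilon)$-approximate fractional arborescence packing remains an interesting open problem."

**Costs.** A minimum-cost union of $k$ disjoint arborescences can be found in $\tilde O(km+k^4n)$ time, by a recent result of Zhou [Zho26]. The earlier bounds are $\tilde O(kmn)$ by Gabow and, for integer costs up to $C$, $\tilde O(km\sqrt n\log C)$ by Gabow and Xu; see [Gab95, Zho26].

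### 1.2 New results

**Theorem 1 (unit capacities).** Let $k\ge1$ be an integer and $0<\varepsilon\le1$. For each item below, there is a Las Vegas algorithm that returns either a rooted cut with fewer than $k$ entering edges, or the stated output.

- **(a)** A list of $qk$ arborescences with congestion at most $(1+\varepsilon)q$, where $q=\lceil27\varepsilon^{-2}\ln(2m)\rceil$. This gives a fractional packing of value $k/(1+\varepsilon)$. The expected time is $m^{1+o(1)}/\varepsilon^2$.
- **(b)** A list of $k$ arborescences with congestion $O(\log m/\log\log m)$. The expected time is $m^{1+o(1)}$.
- **(c)** A list of $k$ arborescences that together contain at least $(1-\varepsilon)k(n-1)$ distinct edges. The expected time is $m^{1+o(1)}+\tilde O(m)\,\varepsilon^{-O(1)}$.

Part (a) improves the certified lower bound on $\lambda$ in [JLSW25] from $k/n^{o(1)}$ to $k/(1+\varepsilon)$. With $k=\lambda$, it answers the approximate case of the question above. Part (b) directly strengthens the packing theorem of [JLSW25].

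With capacities, an explicit packing can have quadratic size. For example, join $r$ to $u_1,\dots,u_p$ by edges of capacity $p$, and join each $u_i$ to a vertex $v$ by a unit edge. Then $m=2p$ and $\lambda=p$. Every packing of value $\Omega(p)$ has $\Omega(p)$ arborescences, each with $p+1$ edges. So the running time must depend on the output size.

**Theorem 2 (capacities).** Let $c$ be positive integer capacities and $0<\varepsilon\le1$.

- **(a)** Given an integer $k\ge1$, a Las Vegas algorithm returns either a rooted cut of capacity less than $k$, or $N=O(k\varepsilon^{-2}\log^2m)$ arborescences with $\sum_iT_i\le(1+\varepsilon)Nc/k$. Its expected time is $(m+nk/\varepsilon^2)\,m^{o(1)}$.
- **(b)** Let $\tau\le m$ be the least number of arborescences in a fractional packing of value at least $(1-\varepsilon/4)\lambda$. Without knowing $\tau$, one can find with high probability a packing of value at least $(1-\varepsilon)\lambda$ in time $(m+n\tau/\varepsilon^3)\,m^{o(1)}$.

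Both theorems rest on an exact algorithm. Define
$$P_k=\{x\in\mathbb R^E_{\ge0}:\ x(\delta(v))=k\text{ for all }v\ne r,\quad x(\delta(S))\ge k\text{ for all rooted cuts }S\}.$$
A *$k$-arborescence* is an integer point of $P_k$. By Edmonds' theorem, this is the same as a sum of $k$ arborescences. Write $[a,b]=\{x:a\le x\le b\}$.

**Theorem 3 (minimum cost).** Let $w$ and $0\le a\le b$ be integer vectors, and suppose $Q=P_k\cap[a,b]$ is nonempty. Let $M\ge2$ bound $m$, $k$ and the absolute values of all entries. For any constant $\gamma$, an integer point minimizing $w\cdot x$ over $Q$ can be found with probability at least $1-M^{-\gamma}$.

The algorithm makes $O(\log M)$ minimum-cost flow calls, each with $O(m+n\log n)$ arcs and integer data of magnitude $M^{O(1)}$. It uses $m\log^{O(1)}M$ additional time.

For polynomially bounded data this is $m^{1+o(1)}$ time for every $k$. The previous bounds are almost linear only for small $k$.

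**Limitations.** We do not obtain $k$ exactly edge-disjoint arborescences in almost-linear time. Theorem 3 returns the optimal edge multiset without a decomposition into arborescences. Unlike [Zho26], it is randomized and needs integer costs.

### 1.3 Approach

For each arborescence $T$, [FLSW26] define a flow relaxation of $P_k$ and a random step that moves $T$ toward a solution of that relaxation. We run their iteration with costs. We prove that after $O(\log M)$ steps, with high probability, the optimum of the relaxation is exactly the optimal $k$-arborescence. This gives Theorem 3.

We then use Theorem 3 to replace a $2\kappa$-arborescence by two $\kappa$-arborescences, and recurse. Each child has half the total multiplicity of its parent, so each level of the recursion takes almost-linear time. The two children may overlap. We control the overlap with one vector of multiplicative weights, shared by the whole recursion.

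## 2. Cited results

**F1** [Edm73]. If integer capacities satisfy $c(\delta(S))\ge k$ for all rooted cuts $S$, then there are $k$ arborescences whose sum is at most $c$. Applying this to scaled rational points shows that $P_k$ is $k$ times the convex hull of the arborescences.

**F2** [Tar76]. A 2-arborescence can be split into two arborescences in $O(n\log n)$ time.

**F3** [BCK+23]. Consider a network with $s$ arcs whose demands, costs, and lower and upper bounds are integers of magnitude at most $M$. An integral minimum-cost flow can be found in $s^{1+o(1)}\log^{O(1)}M$ time.

**F4** [FLSW26, Section 2]. A minimum rooted cut can be found with high probability in $m^{1+o(1)}$ time.

The next two facts are used only for Theorem 1(c).

**F5** [Fra79; Sch03, Chapter 53]. For integer $\kappa$, the system consisting of $0\le x\le1$ and $x(\delta(S))\ge\kappa$ for all rooted cuts $S$ is totally dual integral.

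**F6** [BHKP08]. A $K$-arborescence can be split into $K$ arborescences in $\tilde O(n\,\mathrm{poly}(K))$ time.

## 3. The exchange network

The network and both lemmas in this section are due to [FLSW26], up to small changes. We include proofs for completeness.

Fix an arborescence $T$. The network $\mathcal N(T)$ has a node $s_v$ for each $v\ne r$, a node $y_e$ for each $e\in E$, and a node $t_f$ for each $f\in T$. For every edge $e=(u,v)$ it has:

- an arc $s_v\to y_e$;
- an arc $y_e\to t_f$ for each $f$ on the undirected $u$–$v$ path in $T$.

A *$k$-flow* is a nonnegative flow in which each $s_v$ emits $k$ units, each $t_f$ absorbs $k$ units, and all other nodes conserve flow. Its *trace* $h\in\mathbb R^E$ records the flow entering each $y_e$. Let $F_k(T)$ be the set of traces of $k$-flows.

**Lemma 4.** We have $P_k\subseteq F_k(T)$. Every $h\in F_k(T)$ satisfies $h(\delta(v))=k$ for all $v\neq r$. It also satisfies $h(\delta(S))\ge k$ for every rooted cut $S$ with $T(\delta(S))=1$.

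*Proof.* By F1, convexity and scaling, the inclusion follows if every arborescence $A$ lies in $F_1(T)$. Let $B\subseteq T$. The forest $T-B$ has $|B|+1$ components, so at least $|B|$ edges of $A$ join different components. The tree path of each such edge meets $B$. By Hall's theorem, the nodes $t_f$ have a perfect matching to the nodes $y_e$ with $e\in A$. This gives a 1-flow with trace $A$.

The degree equations hold by definition. If $T(\delta(S))=1$, then $T$ has $|S|-1$ edges inside $S$, and they form a spanning tree of $S$. So all flow through edges with both ends in $S$ is absorbed at these $|S|-1$ tree edges. Hence $h(\delta(S))\ge k|S|-k(|S|-1)=k$. ∎

**Compression.** We use the standard sparse-table representation of tree paths, also used in [Zho26]. For each vertex $v$ and each $j\ge0$ with $2^j\le\operatorname{depth}(v)$, create a node for the block of $2^j$ tree edges directly above $v$. The one-edge blocks are the nodes $t_f$. Every larger block has arcs to its two halves.

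A tree path is the union of at most four blocks, which may overlap. Replace the arcs leaving $y_e$ by arcs to these blocks. Each $y_e$ reaches the same sinks as before, so by path decomposition $F_k(T)$ is unchanged.

From now on $\mathcal N(T)$ means this compressed network. It has $O(m+n\log n)$ arcs and can be built in $\tilde O(m)$ time. It is acyclic, so we may give every arc capacity $kn$ without excluding any $k$-flow.

**Lemma 5.** There is a number $\alpha\in(1/4,1/2]$, depending only on $k$, with the following property. Given $T$ and an integral $k$-flow with trace $h$, we can sample in time $m\log^{O(1)}(mk)$ an arborescence $T'$ with
$$\mathbb E[T']=(1-\alpha)T+\alpha h/k.$$

*Proof.* We use padding and Euler splitting, as in bipartite edge colouring [Alo03]. Let $K$ be the least power of two with $K\ge k$. The paths $s_v\to y_f\to t_f$, where $f\in T$ enters $v$, form a 1-flow with trace $T$. Add $K-k$ copies of it to the given flow. The result is an integral $K$-flow.

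An integral $2\kappa$-flow can be halved without bias, as follows. Every node meets an even number of arcs with odd flow, so these arcs split into undirected cycles. Push one unit around each cycle in a uniformly random direction, and then divide the flow by two. The result is an integral $\kappa$-flow whose expectation is half the original flow.

After $\log_2K$ halvings we have an integral 1-flow. Its trace $\hat h$ has mean $(h+(K-k)T)/K$.

The vector $T+\hat h$ is a 2-arborescence. Indeed, its in-degrees are 2, and by Lemma 4 every rooted cut that $T$ enters only once is also entered by $\hat h$. Split $T+\hat h$ using F2, and return one of the two arborescences uniformly at random. Then $\mathbb E[T']=(T+\mathbb E[\hat h])/2$. This is the claim with $\alpha=k/(2K)$. ∎

## 4. Minimum-cost $k$-arborescences

Let $Q=P_k\cap[a,b]$ and $R(T)=F_k(T)\cap[a,b]$. Lemma 4 gives $Q\subseteq R(T)$. Minimizing $w$ over $R(T)$ is a minimum-cost flow problem: give the arc entering $y_e$ the bounds $[a_e,b_e]$ and the cost $w_e$, and give all other arcs cost zero.

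A rooted cut $S$ is *tight* for $z\in P_k$ if $z(\delta(S))=k$. We say that $T$ *fits* $z$ if $T$ enters every tight cut of $z$ exactly once.

**Lemma 6 (a fitting tree makes the relaxation exact).** Suppose $z$ is the unique minimizer of $w\in\mathbb R^E$ over $Q$, and $T$ fits $z$. Then $z$ is the unique minimizer of $w$ over $R(T)$.

*Proof.* Take $h\in R(T)$ with $h\ne z$, and put $z'=z+\eta(h-z)$ for a small $\eta>0$. The point $z'$ satisfies the bounds and the degree equations. It satisfies every cut constraint that is tight for $z$, because $h$ does by Lemma 4. It satisfies the other cut constraints when $\eta$ is small enough. So $z'\in Q\setminus\{z\}$. Therefore $w\cdot z'>w\cdot z$, and hence $w\cdot h>w\cdot z$. ∎

The next fact is classical, and it also follows from Lemma 6.

**Lemma 7.** For integer $k,a,b$, every vertex of $P_k\cap[a,b]$ is integral.

*Proof.* A vertex $z$ uniquely minimizes some $w$. Write $z/k$ as a convex combination of arborescences. Every arborescence enters every rooted cut, so any $T$ with a positive coefficient fits $z$. By Lemma 6, $z$ is the trace of every optimal flow in $\mathcal N(T)$. Some optimal flow is integral. ∎

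Next we show that a nearly feasible, nearly optimal point is close to the optimum. Put $\Delta=2kn$. Every vector in $P_k$ or $F_k(T)$ has $\ell_1$-norm $k(n-1)$, so any two of them are within $\ell_1$-distance $\Delta$.

**Lemma 8 (stability).** Let $w$ be integral with $\|w\|_\infty\le C$, where $C\ge1$. Suppose $w$ has a unique minimizer $z$ over $Q$. If $p\in P_k$ and $u\in[a,b]$ satisfy $w\cdot u\le w\cdot z$ and $\|p-u\|_1\le\eta$, then
$$\|p-z\|_1\le2C\Delta^2\eta.$$

*Proof.* Apply Lemma 7 to the box $[\lfloor p\rfloor,\lceil p\rceil]$. It gives a random $k$-arborescence $Z$ in that box with $\mathbb E[Z]=p$.

Since $a_e$ and $b_e$ are integers, the distance to $[a_e,b_e]$ is an affine function on $[\lfloor p_e\rfloor,\lceil p_e\rceil]$. Therefore
$$\Pr\big[Z_e\notin[a_e,b_e]\big]\le\mathbb E\operatorname{dist}(Z_e,[a_e,b_e])=\operatorname{dist}(p_e,[a_e,b_e])\le|p_e-u_e|.$$
Summing over $e$ gives $\Pr[Z\notin Q]\le\eta$.

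Let $\pi=\Pr[Z\in Q\setminus\{z\}]$. On this event, $w\cdot(Z-z)\ge1$ by integrality and uniqueness. In all cases, $w\cdot(Z-z)\ge-C\Delta$. Hence
$$\pi-C\Delta\eta\le w\cdot(p-z)\le w\cdot(p-u)\le C\eta.$$
It follows that $\Pr[Z\ne z]\le(1+C+C\Delta)\eta\le2C\Delta\eta$. Finally, $\|p-z\|_1\le\Delta\Pr[Z\ne z]$. ∎

### Proof of Theorem 3

**Making the optimum unique.** We use the isolation technique [MVV87, KS01]. Let $B$ be the least power of two with $B\ge2mkM^\gamma$. Choose independent uniform values $\rho_e\in\{0,\dots,B-1\}$, and replace $w$ by $Bkn\,w+\rho$. Every $k$-arborescence $x$ has $0\le\rho\cdot x<Bkn$. So every integer minimizer of the new costs also minimizes the old costs.

Fix an edge $e$ and all other coordinates of $\rho$. As a function of $\rho_e$, the optimal value is a minimum of affine functions with slopes in $\{0,\dots,k\}$. It therefore has at most $k$ breakpoints. Two integer minimizers can differ at $e$ only if $\rho_e$ is a breakpoint. By a union bound and Lemma 7, the minimizer over $Q$ is unique except with probability $mk/B\le M^{-\gamma}/2$.

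Fix a $\rho$ for which it is unique. Write $w$ for the new costs, $z$ for the minimizer, and $C=M^{O(1)}$ for a bound on $\|w\|_\infty$.

**Algorithm.** Let $T_0$ be any arborescence. Choose $t=O(\log M)$ with
$$2mC\Delta^3(3/4)^t\le M^{-\gamma}/2.$$
For $i=0,\dots,t$, do the following.

1. Compute an integral minimum-cost $k$-flow in $\mathcal N(T_i)$ with bounds $a,b$. Let $h_i$ be its trace.
2. If $i<t$, apply Lemma 5 to $T_i$ and this flow to obtain $T_{i+1}$.

Return $h_t$. The stated resource bounds are immediate.

**The mean of $T_t$ is close to $z/k$.** Since $z\in R(T_i)$, we always have $h_i\in[a,b]$ and $w\cdot h_i\le w\cdot z$. Put $p_i=k\,\mathbb E[T_i]\in P_k$. Lemma 5 gives $p_{i+1}=(1-\alpha)p_i+\alpha\,\mathbb E[h_i]$. Thus
$$p_t=\beta kT_0+(1-\beta)u,\qquad\beta=(1-\alpha)^t\le(3/4)^t,$$
where $u$ is a convex combination of $\mathbb E[h_0],\dots,\mathbb E[h_{t-1}]$.

In particular, $u\in[a,b]$ and $w\cdot u\le w\cdot z$. Also $\|p_t-u\|_1=\beta\|kT_0-u\|_1\le\beta\Delta$. Lemma 8 now gives
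$$\|p_t-z\|_1\le2C\Delta^3\beta.$$

**The tree $T_t$ fits $z$ with high probability.** Let $S$ be tight for $z$. Then $T_t(\delta(S))-1$ is a nonnegative integer with mean $(p_t-z)(\delta(S))/k$. So it is nonzero with probability at most $2C\Delta^3\beta$.

There may be exponentially many tight cuts, but their vectors $\mathbf 1_{\delta(S)}$ lie in $\mathbb R^E$. Choose at most $m$ tight cuts whose vectors span those of all tight cuts. Except with probability $2mC\Delta^3\beta\le M^{-\gamma}/2$, the tree $T_t$ enters each chosen cut exactly once.

In that case $kT_t-z$ is orthogonal to the chosen vectors, and hence to the vectors of all tight cuts. So $T_t$ fits $z$, and Lemma 6 gives $h_t=z$. ∎

## 5. Balanced halving

This section combines Theorem 3 with the multiplicative-weights method for packing problems [PST95, You95]. All vectors in the recursion are stored by their supports.

**Proposition 9.** Let $N=2^d\le m^{O(1)}$ with $d\ge1$, and let $0<\eta\le1$. Given an $N$-arborescence $H^0$, we can find with high probability arborescences $T_1,\dots,T_N$ such that
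$$\sum_{i=1}^N T_i(e)\le(1+\eta)H^0_e+\frac{3d\ln(2m)}{\eta}\qquad\text{for every }e\in E.$$
The algorithm uses minimum-cost flow calls with $O(Nn\log^2m)$ arcs in total, and $\tilde O(m+Nn)$ additional time.

*Proof.* **Algorithm.** Set $\theta=1/\lceil2d/\eta\rceil\le1/2$. Maintain one integer weight $\omega_e$ per edge, initially $2N$. The weights are never reset.

Let $H$ be a $2\kappa$-arborescence. The operation $\mathrm{Half}(H)$ has three steps.

1. Apply Theorem 3 on the support of $H$ to find an integer point $Y$ minimizing $\omega\cdot Y$ over $P_\kappa\cap[\lfloor H/2\rfloor,\lceil H/2\rceil]$.
2. Put $\sigma=2Y-H$, and update $\omega_e\leftarrow\lceil(1+\theta\sigma_e)\omega_e\rceil$ on the support of $H$.
3. Return $Y$.

We have $\sigma_e=\pm1$ when $H_e$ is odd, and $\sigma_e=0$ otherwise. The polytope in step 1 contains $H/2$. So it is nonempty, and the weights before the update satisfy
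$$\omega\cdot\sigma\le0.\tag{1}$$

Start with a list containing only $H^0$. In each of $d$ rounds, go through the list and replace each item $H$ by the results of two successive calls to $\mathrm{Half}(H)$. After round $i$ there are $2^i$ items, and each is a $2^{d-i}$-arborescence. After round $d$ we have $N$ arborescences.

There are fewer than $2N$ calls in all. Taking $M$ in Theorem 3 to be a large enough polynomial in $m$, all calls succeed with high probability. Assume that they do.

**The weights stay small.** By (1), a call can increase $\sum_e\omega_e$ only through rounding, and so by at most $m$. Therefore $\sum_e\omega_e\le4Nm$ at all times. In particular, the costs passed to Theorem 3 are polynomially bounded.

Fix an edge $e$. At any time, let $D$ be the sum of $\sigma_e$ over the calls so far, and let $A$ be the sum of $\sigma_e^2$. Weights are only rounded upward, and $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$. Hence
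$$\theta D-\theta^2A\le\ln\frac{\omega_e}{2N}\le\ln(2m).\tag{2}$$

**The loads stay small.** Let $L_i$ be the sum of $H_e$ over the items after round $i$. Thus $L_0=H^0_e$. Put $L=\max_{0\le i\le d}L_i$.

If an item $H$ is replaced by $Y'$ and $Y''$, then $Y'+Y''-H=(\sigma'+\sigma'')/2$. So at the end of round $i$,
$$L_i=H^0_e+D/2.$$
An item contributes 2 to $A$ if $H_e$ is odd, and 0 otherwise. An odd $H_e$ is at least 1. So at the same moment,
$$A\le2(L_0+\dots+L_{i-1})\le2dL.$$
Substitute these into (2) and take the maximum over $i$:
$$L\le H^0_e+\theta dL+\frac{\ln(2m)}{2\theta}.$$
We have $\theta d\le\eta/2$, $(1-\eta/2)^{-1}\le1+\eta\le2$ and $1/\theta\le3d/\eta$. These give the claimed bound on $L_d\le L$.

**Time.** Round $i$ makes $2^i$ calls, each on a support of at most $2^{d-i+1}(n-1)$ edges. Each call solves $O(\log m)$ flow problems. The total number of arcs is therefore
$$O(\log m)\sum_{i=1}^d2^i\big(2^{d-i+1}n+n\log n\big)=O(Nn\log^2m).$$
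Apart from initializing the weights, the remaining work is within a polylogarithmic factor of this. ∎

## 6. The packing theorems

### Proof of Theorem 2(a)

Run F4, and return its cut if the capacity is less than $k$. Otherwise continue as follows. For the analysis, suppose $\lambda\ge k$.

Let $N=2^d$, with $d\ge1$, be the least power of two satisfying
$$N\ge16\,kd\,\varepsilon^{-2}\ln(2m).$$
Then $N=O(k\varepsilon^{-2}\log^2m)$.

By F1 there is a $k$-arborescence $z\le c$. So $P_N\cap[0,\lceil Nc/k\rceil]$ contains $Nz/k$ and is nonempty. Use Theorem 3 to find an integer point $H^0$ in it. Then apply Proposition 9 with $\eta=\varepsilon/2$. The number of resulting arborescences that contain $e$ is at most
$$\Big(1+\frac\varepsilon2\Big)\Big(\frac{Nc_e}{k}+1\Big)+\frac{6d\ln(2m)}{\varepsilon}
\le\Big(1+\frac\varepsilon2\Big)\frac{Nc_e}{k}+\frac{8d\ln(2m)}{\varepsilon}
\le(1+\varepsilon)\frac{Nc_e}{k}.$$
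The last step uses $c_e\ge1$ and the choice of $N$.

Every flow network has $\tilde O(m)$ arcs, so F3 spends $m^{o(1)}$ time per arc. The total time is $(m+nk/\varepsilon^2)\,m^{o(1)}$.

Either kind of output can be checked in $O(m+Nn)$ time. Restart if a subroutine fails, the time bound is exceeded, or the check fails. An attempt succeeds with high probability: by F4 if $\lambda<k$, and by the argument above if $\lambda\ge k$. So the algorithm is Las Vegas. ∎

### Proof of Theorem 1(a) and (b)

If a non-root vertex has in-degree less than $k$, return it as the cut. Otherwise $k(n-1)\le m$, so Theorem 2(a) runs in expected time $m^{1+o(1)}/\varepsilon^2$. If it returns a cut, we are done.

For (a), run it with accuracy $\varepsilon/3$. Draw $qk$ independent uniform samples from the resulting list. Each edge has expected load at most $(1+\varepsilon/3)q$. By the Chernoff bound, its load exceeds $(1+\varepsilon/3)^2q\le(1+\varepsilon)q$ with probability at most $\exp(-\varepsilon^2q/27)\le1/(2m)$.

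For (b), run it with accuracy 1 and draw $k$ independent uniform samples. A sample contains a given edge with probability at most $2/k$. So the edge has load at least $j$ with probability at most
$$\binom kj(2/k)^j\le2^j/j!.$$
This is at most $1/(2m)$ for some $j=O(\log m/\log\log m)$.

In both cases, all edges meet the bound with probability at least $1/2$. Check the loads and resample until they do. ∎

### Proof of Theorem 2(b)

The packing linear program has $m$ capacity constraints, so a basic optimal solution shows that $\tau\le m$.

Compute $\lambda$ by F4. For $K=1,2,4,\dots$, run Theorem 2(a) with capacities $\lfloor Kc/\lambda\rfloor$, target $k=\lceil(1-\varepsilon/2)K\rceil$ and accuracy $\varepsilon/2$. Omit edges of capacity zero; if a vertex becomes unreachable, move to the next $K$. Stop at the first run that returns arborescences.

These arborescences give a packing of value $k/(1+\varepsilon/2)\ge(1-\varepsilon)K$ for the rounded capacities. Scaling by $\lambda/K$ gives the required packing for $c$.

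To bound the last $K$, take a packing of value at least $(1-\varepsilon/4)\lambda$ with weights $\alpha_1,\dots,\alpha_\tau$. The integer weights $\lfloor K\alpha_i/\lambda\rfloor$ are feasible for the rounded capacities. Their sum is at least $(1-\varepsilon/4)K-\tau$. Once $K\ge4\tau/\varepsilon$, this integer sum is at least $k$, so no cut can be returned. Thus the search stops with $K\le8\tau/\varepsilon$. Summing the running times proves the bound. ∎

## 7. Nearly edge-disjoint arborescences

Theorem 1(c) uses a different halving rule. Its analysis is a union bound over dual solutions, a device familiar from sampling arguments for linear programs [DH09]. We analyse the procedure assuming that Theorem 3 always returns an optimum. The actual execution agrees with this one with high probability. Write $x^+=\max(x,0)$.

**Lemma 10.** Let $H$ be a $K$-arborescence with $K\ge2$, and put $\mu=K(n-1)$. Two calls to Theorem 3, on graphs with $\mu$ edges, give a $\lceil K/2\rceil$-arborescence $Y'$ and a $\lfloor K/2\rfloor$-arborescence $Y''$ with
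$$\mathbb E\sum_e(H_e-Y'_e-Y''_e)^+\le6\mu\sqrt{(\ln n)/K}.$$

*Proof.* View $H$ as a multigraph with $\mu$ edges of unit capacity. Independently colour each edge red with probability $\lceil K/2\rceil/K$, and blue otherwise. Choose $Y'\subseteq H$ with as few blue edges as possible, and $Y''\subseteq H$ with as few red edges as possible.

Since $|Y'|+|Y''|=\mu$, the number of unused edges equals $|Y'\cap Y''|$. Every shared edge has the wrong colour for one of the two. So this number is at most the sum of the two optimal values. It suffices to bound the expectation of each by $3\mu\sqrt{(\ln n)/K}$.

Consider either problem. Let $\kappa$ be its target connectivity, let $p=\kappa/K$, and let $\mathrm{OPT}$ be its value. Its costs $w_e\in\{0,1\}$ are independent with mean $1-p$. By F1, F5 and duality, there is a multiset $\mathcal L$ of rooted cuts such that
$$\mathrm{OPT}=\kappa|\mathcal L|-\sum_e(g_e-w_e)^+,\qquad g_e=|\{S\in\mathcal L:e\in\delta(S)\}|.$$

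We may assume that $\mathcal L$ is laminar. Indeed, replacing two intersecting, non-nested sets by their union and intersection increases no $g_e$. It also increases $\sum_{S\in\mathcal L}|S|^2$, so this process ends.

Every rooted cut of $H$ has at least $K$ entering edges, so $\sum_eg_e\ge K|\mathcal L|$. This has two consequences. First,
$$0\le\mathrm{OPT}\le\mu-(K-\kappa)|\mathcal L|.$$
Since $K-\kappa\ge K/3$, we get $|\mathcal L|\le3n$. Second,
$$\mathrm{OPT}\le X_{\mathcal L}:=\sum_e\big(pg_e-(g_e-w_e)^+\big).$$

The sets of a laminar family are intervals in some ordering of the vertices. So there are at most $n!\,(n^2)^{3n}\le n^{7n}$ possible multisets $\mathcal L$.

Fix one of them. A term of $X_{\mathcal L}$ is zero if $g_e=0$, and equals $w_e-(1-p)g_e$ if $g_e\ge1$. Thus the terms are independent, have nonpositive means, and each lies in an interval of length 1. Hoeffding's lemma gives $\mathbb E\exp(sX_{\mathcal L})\le\exp(s^2\mu/8)$ for $s>0$. By Jensen's inequality,
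$$\mathbb E[\mathrm{OPT}]\le\mathbb E\max_{\mathcal L}X_{\mathcal L}\le\min_{s>0}\Big(\frac{7n\ln n}{s}+\frac{s\mu}{8}\Big)=\sqrt{3.5\,\mu n\ln n}.$$
Since $n\le2\mu/K$, this is at most $3\mu\sqrt{(\ln n)/K}$. ∎

### Proof of Theorem 1(c)

Handle small in-degrees and the case $\lambda<k$ as in Section 6. Use Theorem 3 to find a $k$-arborescence $z\in\{0,1\}^E$. It has $k(n-1)\le m$ edges.

Put $K_0=\lceil3600\varepsilon^{-2}\ln n\rceil$. Starting from $z$, recursively apply Lemma 10 to every $K$-arborescence with $K>K_0$. Split the remaining items exactly using F6. This produces $k$ arborescences.

The number of edges of $z$ missing from all of them is at most the sum of the losses $\sum_e(H_e-Y'_e-Y''_e)^+$ over all splits. At depth $i$ of the recursion, each $K$ is $\lfloor k/2^i\rfloor$ or $\lceil k/2^i\rceil$, and the values $\mu$ sum to at most $k(n-1)$. A split at this depth requires $k/2^i>K_0$, and then $K\ge k/2^{i+1}$. So the expected number of missing edges is at most
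$$6k(n-1)\sqrt{\ln n}\sum_{i:\,2^i<k/K_0}\sqrt{2^{i+1}/k}\ \le\ 30k(n-1)\sqrt{\frac{\ln n}{K_0}}\ \le\ \frac\varepsilon2\,k(n-1).$$
By Markov's inequality, an attempt succeeds with constant probability. We check the output and restart as before.

The recursion has $O(\log m)$ levels, and each takes $m^{1+o(1)}$ time. The at most $k$ calls to F6 take $\tilde O(kn\,\mathrm{poly}(K_0))=\tilde O(m)\,\varepsilon^{-O(1)}$ time in total. ∎

## 8. A consequence for network design

**Corollary 11.** For every $k$ and polynomially bounded nonnegative integer costs, a 2-approximate minimum-cost $k$-edge-connected spanning subgraph of a $k$-edge-connected undirected graph can be found with high probability in $m^{1+o(1)}$ time.

This replaces the $\tilde O(km+k^4n)$ bound of [Zho26] for such costs.

*Proof.* We use the reduction of Khuller and Vishkin [KV94]. Replace each edge by two opposite unit-capacity edges of the same cost. Choose any root, and compute a minimum-cost $k$-arborescence by Theorem 3. By F1, the bidirected optimal subgraph contains a $k$-arborescence, so the one we compute costs at most twice the optimum. Its underlying undirected graph is $k$-edge-connected, because the edges entering a rooted cut come from distinct undirected edges. ∎
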